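\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\kin}{\mathrm{kin}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title{Free boundary regularity for nonlinear kinetic Fokker-Planck equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

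\begin{abstract}
We prove the kinetic counterpart of the theorems of Caffarelli and of Kinderlehrer and Nirenberg on the obstacle problem, for a general class of nonlinear kinetic Fokker-Planck equations. Solutions are Lipschitz in time and space and $C^{1,1}$ in velocity. Where the obstacle is a strict supersolution, every free boundary point is of one of two kinds. Either the free boundary is a $C^\infty$ hypersurface near it, in all variables, or the contact set has density zero there and the solution has a unique polynomial blow-up. The smoothness of the free boundary is new already for the Kolmogorov operator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The kinetic obstacle problem}
This paper determines the regularity of the free boundary in the obstacle problem
\begin{equation}\label{eq.main}
\min\{\cN f,\,f-\psi\}=0\quad\text{in }D,\qquad
\cN f:=\partial_tf+v\cdot\nabla_xf-\dv_v(a(z,\nabla_vf))-b(z,f,\nabla_vf).
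\end{equation}
Here $z=(t,x,v)$ ranges over an open set $D\subset\R\times\R^n\times\R^n$, $n\geq1$. The data are always subject to the following conditions.

\begin{assumption}\label{assump}
The obstacle $\psi(z)$, the vector field $a(z,\xi)$ and the function $b(z,s,\xi)$ are of class $C^\infty$. There is $\Lambda\geq1$ such that for all $z\in D$, $s\in\R$ and $\xi,\zeta\in\R^n$,
\[
|a|+|\nabla_za|\leq\Lambda|\xi|,\qquad|\nabla_\xi a|\leq\Lambda,\qquad\nabla_\xi a\,\zeta\cdot\zeta\geq\Lambda^{-1}|\zeta|^2,\qquad|b|\leq\Lambda(1+|s|+|\xi|).
\]
\end{assumption}

For linear $\cN$, problem \eqref{eq.main} describes the optimal stopping of a Langevin process, and the free boundary $\Gamma:=D\cap\partial\{f>\psi\}$ is the boundary of the stopping region. The best known example is the exercise boundary of an American Asian option, see \cite{DPP08,FNPP10}.

The regularity theory of the nonlinear operators in \eqref{eq.main} was begun by Garain and Nystr\"om \cite{GN23}. Kim, Lee and Nowak \cite{KLN25} carried it to the level of the velocity gradient. Their estimates imply that $\nabla_vf$ is H\"older continuous for solutions of \eqref{eq.main}, and this is our starting point. The diffusion acts on only $n$ of the $2n+1$ variables. We ask whether its hypoelliptic smoothing effect nevertheless reaches the free boundary.

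\subsection{Smooth free boundaries for the Kolmogorov operator}
The question is already of interest for $a=\xi$, $b=-1$ and $\psi=0$. We state the answer in this case first.

\begin{theorem}[Model case]\label{thm.model}
Let $u\geq0$ be continuous, with $\nabla_vu\in L^2_\loc(D)$, and assume that
\begin{equation}\label{eq.model}
\Delta_vu-\partial_tu-v\cdot\nabla_xu=\chi_{\{u>0\}}\quad\text{in }D.
\end{equation}
Let $z_0\in D\cap\partial\{u>0\}$. Then either $\{u=0\}$ has density zero at $z_0$ with respect to kinetic cylinders, or $\partial\{u>0\}$ is a $C^\infty$ hypersurface near $z_0$ and $u$ is $C^\infty$ up to it.
\end{theorem}

To our knowledge, the best previous result at general regular points is that the free boundary is $C^{1,\alpha}$ in the intrinsic sense \cite{Nys26}. On the intrinsic scale $t$ has order two and $x$ has order three, so that such regularity does not provide a single derivative in $t$ or $x$.

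\subsection{Setting}
We write $Y:=\partial_t+v\cdot\nabla_x$ and
\[
z\circ z':=(t+t',x+x'+t'v,v+v'),\qquad S_rz:=(r^2t,r^3x,rv),\qquad\|z\|:=\max\{|t|^{\frac12},|x|^{\frac13},|v|\}.
\]
The operators $Y$ and $\nabla_v$ commute with the left translations $z\mapsto z_0\circ z$. We use both two-sided and backward kinetic cylinders,
\[
\cQ_r(z_0):=\{z_0\circ z:\|z\|<r\},\qquad Q_r(z_0):=\cQ_r(z_0)\cap\{t\leq t_0\},
\]
and omit $z_0$ when it is the origin.

\begin{definition}[Weak solutions]
A function $f\in C(D)$ with $\nabla_vf\in L^2_\loc(D)$ is a weak solution to \eqref{eq.main} if $f\geq\psi$ and, in the sense of distributions, $\cN f\geq0$ in $D$ and $\cN f=0$ in $\{f>\psi\}$.
\end{definition}

\begin{definition}[Regular and singular points]
Let $\Gamma_+:=\Gamma\cap\{\cN\psi>0\}$. A point $z_0\in\Gamma_+$ is \emph{regular} if
\[
\limsup_{r\to0}\frac{|\{f=\psi\}\cap Q_r(z_0)|}{|Q_r|}>0,
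\]
and \emph{singular} otherwise. The set of singular points is denoted by $\Sigma$.
\end{definition}

As in the elliptic problem, some condition like $\cN\psi>0$ is necessary. Indeed, if $b=0$, then $f=0$ solves \eqref{eq.main} for every $\psi\leq0$, and the contact set can be any closed set.

\subsection{Regularity of solutions and free boundaries}
In the next three theorems, $f$ is a weak solution to \eqref{eq.main}.

\begin{theorem}[Optimal regularity]\label{thm.opt}
The derivatives $\partial_tf$, $\nabla_xf$ and $\nabla_v^2f$ belong to $L^\infty_\loc(D)$.
\end{theorem}

The solutions $(-t)_+$ and $\frac12(v_1)_+^2$ of \eqref{eq.model} show that $\partial_tf$ and $\nabla_v^2f$ need not be continuous. Our main result is the following.

\begin{theorem}[Smoothness at regular points]\label{thm.reg}
Every regular point has a neighbourhood $\cU$ on which
\[
f-\psi=\tfrac12(\Phi_+)^2\qquad\text{for some }\Phi\in C^\infty(\cU)\text{ with }\nabla_v\Phi\neq0.
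\]
In particular, the regular points form a relatively open subset of $\Gamma$, this set is a non-characteristic $C^\infty$ hypersurface of $\R^{2n+1}$, and $f$ is $C^\infty$ up to it from either side.
\end{theorem}

Theorem \ref{thm.model} is a special case. The remaining points of $\Gamma_+$ are described by the next result.

\begin{theorem}[Structure at singular points]\label{thm.sing}
The set $\Sigma$ is relatively closed in $\Gamma_+$. For every $z_0\in\Sigma$ there is a unique polynomial $P_{z_0}(z)=\frac12M_{z_0}v\cdot v-m_{z_0}t$, with $M_{z_0}$ symmetric, such that
\begin{equation}\label{eq.sing}
\sup_{z\in Q_r}|(f-\psi)(z_0\circ z)-P_{z_0}(z)|=o(r^2)\quad\text{as }r\to0.
\end{equation}
It satisfies $M_{z_0}\geq0$, $m_{z_0}\geq0$ and $\tr\big(\nabla_\xi a(z_0,\nabla_v\psi(z_0))M_{z_0}\big)+m_{z_0}=\cN\psi(z_0)$. The map $z_0\mapsto P_{z_0}$ is continuous, and \eqref{eq.sing} is uniform on compact subsets of $\Sigma$. Near $v_0$, the set $\{v:(t_0,x_0,v)\in\Sigma\}$ is contained in a $C^1$ manifold of dimension $\dim\ker M_{z_0}$.
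\end{theorem}

\begin{remark}[Other transport operators]
The results are local, so that Assumption \ref{assump} is needed only locally in $z$. They therefore apply to the arithmetic Asian option, where $n=1$ and $a=\frac12\sigma^2v^2\xi$ on $\{v>0\}$, wherever the payoff is smooth. They also apply to transport operators $\partial_t+p(z)\cdot\nabla_x$ with $p$ smooth and $\det\nabla_vp\neq0$, such as the relativistic one. Indeed, taking $p$ as the new velocity gives locally an operator of the form \eqref{eq.main}.
\end{remark}

\subsection{Related previous results}
For the classical obstacle problem, Caffarelli \cite{Caf77} proved that the free boundary is $C^1$ near points where the contact set has positive density, and Kinderlehrer and Nirenberg \cite{KN77} proved that it is then smooth. The structure of the singular set goes back to \cite{Caf98}. The parabolic theory was developed in \cite{CPS04,Bla06,LM15}, among other works.

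For linear operators of Kolmogorov type, solutions were constructed in \cite{DPP08}. Frentz, Nystr\"om, Pascucci and Polidoro \cite{FNPP10} proved their optimal regularity on the intrinsic scale. The free boundary has been studied only recently. For \eqref{eq.model}, Bowman \cite{Bow25} discovered that $\nabla_xu$ is bounded. He deduced an almost monotonicity formula, showed that blow-ups solve the parabolic obstacle problem, and obtained a first regularity result for the free boundary. Nystr\"om \cite{Nys26} then proved the intrinsic $C^{1,\alpha}$ regularity mentioned above. Jeon, Kim and Oh \cite{JKO26} obtained regularity in the Euclidean sense under a cone condition.

Thus, for \eqref{eq.model}, Theorem \ref{thm.opt} and the dichotomy of blow-ups are due to \cite{FNPP10,Bow25}. Theorem \ref{thm.reg} appears to be new for every kinetic operator, and we know of no earlier free boundary result for nonlinear kinetic equations.

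\subsection{Technical approach and novelties}
The classical routes to higher regularity are the hodograph transform \cite{KN77} and higher order boundary Harnack inequalities \cite{DSS15,BG16}. Both require regularity of $\Gamma$ as an input. The first also makes the transport field depend on the unknown. We use neither, and pass from flatness at one scale directly to expansions of every order.

To this end we compare $u=f-\psi$ with $\frac12(\phi_+)^2$, where $\phi$ is a polynomial of high degree which solves the equation up to high order at a given point. Such polynomials form a manifold. By the monotone structure of the obstacle problem, the positive and negative parts of $u-\frac12(\phi_+)^2$ are subsolutions across both free boundaries, up to a small error. The De Giorgi estimates then show that the normalized difference converges to a solution of the Kolmogorov equation in $\{v_n>0\}$ with zero boundary values. This limit is smooth. After division by $v_n$, its Taylor polynomial is a tangent vector to the manifold, and moving $\phi$ in this direction improves the approximation. Kinetic expansions of order $3m+1$ control Euclidean derivatives of order $m$, and Whitney's extension theorem finishes the proof.

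The same subsolution property, applied to differences in $x$, yields both the Lipschitz bound in Theorem \ref{thm.opt} and the smoothness of the limit.

Several ingredients are borrowed. Improvement of flatness by compactness follows \cite{Sav07,DS11}, and the correction of approximating polynomials follows \cite{DSS15}. Squares of polynomials serve as an ansatz at singular points in \cite{FRS20}. Fractional difference quotients are iterated as in \cite{CC95,KLN25}, and a gain of regularity in $x$ from $L^1$ data is also a key step in \cite{KLN25}. The reduction of blow-ups to the parabolic problem is Bowman's idea. After this reduction we use the formulas of Weiss \cite{Wei99} and Monneau \cite{Mon03}, much as in \cite{Bla06,LM15}.

\subsection{Outline}
Section \ref{sec2} collects known estimates and proves two lemmas on difference quotients in $x$. Theorem \ref{thm.opt} is proved in Section \ref{sec3}, and blow-ups are classified in Section \ref{sec4}. Section \ref{sec5} contains the improvement of flatness and the proofs of Theorems \ref{thm.reg} and \ref{thm.sing}.

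\section{Preliminaries}\label{sec2}
From now on $\nabla$, $\dv$ and $\Delta$ act on $v$, while $D^j$ denotes Euclidean derivatives of order $j$ in all variables. We set $\cK:=Y-\Delta$. The constant $c$ may change from line to line. The space $C^\beta_\kin$ is the H\"older space defined by $\|z^{-1}\circ z'\|$. On bounded sets, $\|z^{-1}\circ z'\|\leq c|z-z'|^{1/3}$. In this section $D_0\Subset D$ are bounded open sets, and $c$ may depend on them.

\subsection{Known estimates}
A measurable matrix field $A$ is called \emph{elliptic} if $|A|\leq\Lambda$ and $A\zeta\cdot\zeta\geq\Lambda^{-1}|\zeta|^2$. We enlarge $\Lambda$ when necessary. If $w,\nabla w,e\in L^2_\loc$, then Kato's inequality holds:
\begin{equation}\label{eq.kato}
Yw-\dv(A\nabla w)=e\quad\Longrightarrow\quad Yw_+-\dv(A\nabla w_+)\leq e\chi_{\{w>0\}}.
\end{equation}
It follows from the chain rule, which is justified by averaging over left translations. A locally bounded function $w\geq0$ with $\nabla w\in L^2_\loc$ is a \emph{subsolution with source $\kappa$}, where $\kappa\geq0$ is a constant, if for some elliptic $A$
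\[
Yw-\dv(A\nabla w)\leq\Lambda(|\nabla w|+w)+\kappa.
\]

\begin{lemma}[De Giorgi estimates, \cite{GIMV19,GM22}]\label{lem.dg}
\textup{(i)} A subsolution $w$ with source $\kappa$ in $D$ satisfies
\[
\|w\|_{L^\infty(D_0)}+\|\nabla w\|_{L^2(D_0)}\leq c(\|w\|_{L^1(D)}+\kappa).
\]
\textup{(ii)} Let $A$ be elliptic and $|B|\leq\Lambda$. There is $\alpha=\alpha(n,\Lambda)>0$ such that weak solutions to $Yw-\dv(A\nabla w)=B\cdot\nabla w+e$ in $D$ satisfy
\[
\|w\|_{C^\alpha_\kin(D_0)}+\|\nabla w\|_{L^2(D_0)}\leq c(\|w\|_{L^\infty(D)}+\|e\|_{L^\infty(D)}).
\]
\end{lemma}

The zero order term in (i) is removed by the factor $e^{-\Lambda t}$. Symmetry of $A$ plays no role in these estimates, see \cite{GN23} and \cite[Section 2.4]{KLN25}. The next lemma is the form in which we use the results of Kim, Lee and Nowak.

\begin{lemma}[Gradient estimates]\label{lem.kln}
\textup{(i)} Let $f$ be continuous, $\nabla f\in L^2_\loc$ and $|Yf-\dv(a(z,\nabla f))|\leq c(1+|\nabla f|)$. Then $f$ and $\nabla f$ are locally in $C^\beta_\kin$ for some $\beta\in(0,\alpha)$.

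\textup{(ii)} Let $\beta\in(0,\alpha)$, let $A\in C^\beta_\kin(D)$ be elliptic and $|B|\leq\Lambda$. Then weak solutions to
\begin{equation}\label{eq.lin}
Yw-\dv(A\nabla w+G)=B\cdot\nabla w+e\quad\text{in }D
\end{equation}
satisfy, with $c$ depending also on $\beta$ and $\|A\|_{C^\beta_\kin}$,
\[
\|w\|_{C^\beta_\kin(D_0)}+\|\nabla w\|_{C^\beta_\kin(D_0)}\leq c\big(\|w\|_{L^\infty(D)}+\|G\|_{C^\beta_\kin(D)}+\|e\|_{L^\infty(D)}\big).
\]
\end{lemma}

\begin{proof}
For $Yf-\dv(a(z,\nabla f))=\mu$, the following local implications are proved, with estimates, in \cite[Section 1.4]{KLN25}. If $\mu\in L^q$ with $2\leq q<4n+2$, then $\nabla f\in L^{q^*}$, where $\frac1{q^*}=\frac1q-\frac1{4n+2}$. If $\mu\in L^{(4n+2)/(1-\beta)}$ and $\beta$ is small, then $\nabla f\in C^\beta_\kin$. We apply the first implication finitely many times, then the second, and then Lemma \ref{lem.dg}(ii). This gives (i).

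For linear equations with coefficients in $C^\beta_\kin$, the same implications hold for every $\beta\in(0,1)$. Moreover, if the only datum is $\dv G$, then $w$ and $\nabla w$ are locally bounded in $C^\beta_\kin$ in terms of their $L^2$ norms and $\|G\|_{C^\beta_\kin}$, see \cite[Sections 1.4 and 5.2]{KLN25}. In (ii), the energy estimate bounds $\nabla w$ locally in $L^2$. Extend $A$ by the identity, and write $w=w_1+w_2$, where $w_1$ solves the Cauchy problem with zero initial value and a cutoff of $B\cdot\nabla w+e$ as datum \cite{AIN24}. Then $w_2$ locally has only the datum $\dv G$, and the iteration from (i) applies to $w_1$.
\end{proof}

\subsection{Difference quotients}
For a coordinate vector $\mathbf e$ of $\R^{2n+1}$ and $h\in\R$, put $\delta_hw(z):=w((h\mathbf e)\circ z)-w(z)$. These differences commute with $Y$ and $\nabla$. They correspond to the vector fields
\begin{equation}\label{eq.Z}
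\partial_t,\qquad\partial_{x_i},\qquad\partial_{v_i}+t\partial_{x_i}.
\end{equation}

\begin{lemma}\label{lem.iter}
Let $q\in\{1,\infty\}$ and $\theta>0$. Assume that for all $D_1\Subset D_2\Subset D$ there is $c$ such that
\[
\|\delta_h^2w\|_{L^q(D_1)}\leq c|h|^\theta\big(\|\delta_hw\|_{L^q(D_2)}+\kappa|h|\big)\quad\text{for }|h|\leq1/c.
\]
Then $\|\delta_hw\|_{L^q(D_0)}\leq c(\|w\|_{L^q(D)}+\kappa)|h|$ for $|h|\leq1/c$.
\end{lemma}

\begin{proof}
We have $\delta_h=2^{-m}\delta_{2^mh}-\sum_{j<m}2^{-j-1}\delta^2_{2^jh}$. Choose $m$ so that $2^m|h|$ is comparable to a small constant. Then a bound $O(|h|^s)$ for second differences, with $s\neq1$, gives a bound $O(|h|^{\min\{s,1\}})$ for first differences. Decrease $\theta$ so that $1/\theta\notin\mathbb N$, and apply this for $s=\theta,2\theta,\dots$ on a finite chain of nested sets.
\end{proof}

\begin{lemma}[Lipschitz continuity in $x$]\label{lem.lip}
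Let $u\in L^\infty(D)$. Assume that for every $x$-direction $\mathbf e$ and every $h$, the functions $(\delta_hu)_\pm$ are subsolutions with source $\kappa|h|$ on their domain of definition. Then $\|\nabla_xu\|_{L^\infty(D_0)}\leq c(\|u\|_{L^\infty(D)}+\kappa)$.
\end{lemma}

\begin{proof}
Let $D_1\Subset D_2\Subset D$, let $h$ be small, and put $w:=(\delta_hu)_\pm$ and $M:=\|w\|_{L^1(D_2)}+\kappa|h|$. By Lemma \ref{lem.dg}(i), $\nabla w$ is bounded by $cM$ in $L^2_\loc(D_2)$. The distribution
\[
\Lambda(|\nabla w|+w)+\kappa|h|-Yw+\dv(A\nabla w)
\]
is a nonnegative measure. Testing with a cutoff shows that its mass on compact subsets of $D_2$ is at most $cM$. Hence, for $\zeta\in C_c^\infty(D_2)$ equal to one near $\overline{D_1}$,
\[
\cK(\zeta w)=\nu+\dv F,\qquad|\nu|(\R^{2n+1})+\|F\|_{L^1}\leq cM,
\]
with $\nu$ and $F$ compactly supported. So $\zeta w$ is the potential of $\nu+\dv F$ with respect to Kolmogorov's fundamental solution. At time lag $\tau$ this is the Gaussian
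\[
E_\tau(x,v;x',v')=c_n\tau^{-2n}\exp\Big(-\frac{|v-v'|^2}{4\tau}-\frac{3|x-x'-\frac\tau2(v+v')|^2}{\tau^3}\Big).
\]
For bounded $\tau$ it satisfies
\[
\iint\big(|\delta_hE_\tau|+|\delta_h\nabla_{v'}E_\tau|\big)\,dx\,dv\leq c\,\tau^{-1/2}\min\{1,|h|\tau^{-3/2}\}.
\]
The integral of the right-hand side in $\tau$ is at most $c|h|^{1/3}$. Therefore $\|\delta_hw\|_{L^1(D_1)}\leq c|h|^{1/3}M$. Since this holds for both signs, Lemma \ref{lem.iter} applies to $u$ with $q=1$. Lemma \ref{lem.dg}(i) turns the resulting $L^1$ bound for $\delta_hu$ into an $L^\infty$ bound.
\end{proof}

Let $\Pi_k$ be the space of polynomials of kinetic degree at most $k$, where $t,x,v$ have degrees $2,3,1$. We write $|p|_*$ for the largest modulus of a coefficient of $p$. The operator $\cK$ lowers the degree of a monomial by exactly two. The next lemma is an instance of hypoellipticity at a non-characteristic boundary, cf.\ \cite{KoN65}. We include a short proof.

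\begin{lemma}[The half-space problem]\label{lem.half}
Let $|H|\leq1$ and $\nabla H\in L^2_\loc$ in $\cQ_1$. Assume that $H=0$ in $\{v_n<0\}$ and $\cK H=0$ in $\{v_n>0\}$. Then for every $N\geq2$ there is $p\in\Pi_{N-1}$ such that, with $c_*=c_*(n,N)$,
\[
\cK(v_np)=0,\qquad|p|_*\leq c_*,\qquad|H-(v_n)_+p|\leq c_*\|z\|^{N+1}\quad\text{a.e. in }\cQ_{1/2}.
\]
\end{lemma}

\begin{proof}
We first show that $w:=H_+$ satisfies $\cK w\leq0$ across $\{v_n=0\}$. It does so in $\{v_n>0\}$ by \eqref{eq.kato}. Given a test function $\varphi\geq0$, we test with $\varphi\min\{1,(v_n)_+/\varepsilon\}$. The second factor is annihilated by $Y$. As $w$ has zero trace on $\{v_n=0\}$, the only additional term is
\[
\frac1\varepsilon\int_{\{0<v_n<\varepsilon\}}\varphi\,\partial_{v_n}w\geq-\frac1\varepsilon\int_{\{0<v_n<\varepsilon\}}w\,|\partial_{v_n}\varphi|\longrightarrow0,
\]
and the claim follows.

The same argument applies to $\pm\delta_hH$ for $x$-directions. So $\nabla_xH$ is locally bounded by Lemma \ref{lem.lip}, and $\nabla\nabla_xH\in L^2_\loc$ by Lemma \ref{lem.dg}(i). Thus $\partial_{x_i}H$ satisfies the hypotheses on smaller cylinders, up to a constant factor. By induction, all $\partial_x^\gamma H$ are locally bounded. For a.e.\ fixed $x$ they solve
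\[
(\partial_t-\Delta)\partial_x^\gamma H=-v\cdot\nabla_x\partial_x^\gamma H\quad\text{in }\{v_n>0\},\qquad\partial_x^\gamma H=0\quad\text{on }\{v_n=0\}.
\]
We apply the boundary H\"older estimate for the heat equation and then, repeatedly, the boundary Schauder estimate, each time for all $\gamma$. This bounds every derivative of $H$ in $\cQ_{3/4}\cap\{v_n>0\}$. The Taylor polynomial of kinetic degree $N$ at the origin vanishes on $\{v_n=0\}$ and is annihilated by $\cK$. We write it as $v_np$.
\end{proof}

\section{Optimal regularity of solutions}\label{sec3}
From here on, constants may depend on the data, on $f$ and on a compact subset of $D$ in which we work.

\subsection{Reduction and scaling}
Put $u:=f-\psi$, $g:=\cN\psi$ and $\cP w:=\cN(\psi+w)$. Then
\[
\cP w=Yw-\dv(\bar a(z,\nabla w))-\bar b(z,w,\nabla w),\qquad\bar a(z,0)=0,\quad\bar b(z,0,0)=-g(z),
\]
where $\bar a(z,\xi):=a(z,\nabla\psi+\xi)-a(z,\nabla\psi)$ and $\bar b$ is smooth.

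\begin{lemma}\label{lem.basic}
We have $0\leq\cP u\leq g\chi_{\{u=0\}}$. The functions $u$ and $\nabla u$ are locally in $C^\beta_\kin$, and $\nabla u=0$ on $\{u=0\}$. Moreover, with an elliptic $A$ which is locally in $C^\beta_\kin$,
\begin{equation}\label{eq.ulin}
Yu-\dv(A\nabla u)\in L^\infty_\loc,\qquad Yu-\dv(A\nabla u)\leq\bar b(z,u,\nabla u)\chi_{\{u>0\}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A:=\int_0^1\nabla_\xi\bar a(z,s\nabla u)\,ds$, so that $A\nabla u=\bar a(z,\nabla u)$. Apply \eqref{eq.kato} to $u-\varepsilon$ in the open set $\{u>0\}$. The resulting inequality holds in all of $D$, because $(u-\varepsilon)_+$ vanishes near $\{u=0\}$. Letting $\varepsilon\to0$ gives the inequality in \eqref{eq.ulin}. Since $\nabla u=0$ a.e.\ on $\{u=0\}$, it says that $\cP u\leq g\chi_{\{u=0\}}$. Hence $\cN f\in L^\infty_\loc$, and Lemma \ref{lem.kln}(i) applies to $f$. The remaining claims follow.
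\end{proof}

For $z_1\in D$ and small $r>0$ we set $w_{z_1,r}(z):=r^{-2}w(z_1\circ S_rz)$. Then $\cP_{z_1,r}w_{z_1,r}=(\cP w)(z_1\circ S_r\,\cdot)$, where $\cP_{z_1,r}$ is the operator with coefficients
\begin{equation}\label{eq.scale}
\Big(\int_0^1\nabla_\xi\bar a(z_1\circ S_rz,\lambda r\xi)\,d\lambda\Big)\xi\qquad\text{and}\qquad\bar b(z_1\circ S_rz,r^2s,r\xi).
\end{equation}
These are smooth in all arguments, including $z_1$ and $r$, up to $r=0$.

We will often compare two functions $w_1,w_2$ with bounded values and gradients and with $\cP w_i\in L^\infty$. By the mean value theorem, $w:=w_1-w_2$ solves
\begin{equation}\label{eq.diff}
Yw-\dv(A\nabla w)-B\cdot\nabla w-Cw=\cP w_1-\cP w_2,
\end{equation}
where $A$, $B$, $C$ are averages of $\nabla_\xi\bar a$, $\nabla_\xi\bar b$, $\partial_s\bar b$. By \eqref{eq.kato},
\begin{equation}\label{eq.comp}
(\cP w_1-\cP w_2)\sgn w\leq\kappa\quad\Longrightarrow\quad w_\pm\text{ are subsolutions with source }\kappa.
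\end{equation}
The same holds for $\cP_{z_1,r}$.

\subsection{Growth and interior estimates}

\begin{lemma}[Quadratic growth]\label{lem.growth}
For every compact $K\subset D$ there are $c,r_0>0$ such that $u\leq cr^2$ in $\cQ_r(z_1)$ whenever $z_1\in K$, $u(z_1)=0$ and $r\leq r_0$.
\end{lemma}

\begin{proof}
Let $\theta(r)$ be the supremum of $\|u_{z_1,s}\|_{L^\infty(\cQ_1)}$ over $s\in[r,r_0]$ and $z_1\in K\cap\{u=0\}$. Suppose that $\theta$ is unbounded. Then there are points $z_k\in K\cap\{u=0\}$ and radii $r_k\to0$ such that $\theta(r_k)\to\infty$ and $w_k:=u_{z_k,r_k}/\theta(r_k)$ satisfies
\[
w_k(0)=0,\qquad\sup_{\cQ_1}w_k\geq\tfrac12,\qquad0\leq w_k\leq R^2\ \text{ in }\cQ_R\ \text{ for }1\leq R\leq r_0/r_k.
\]
By \eqref{eq.ulin} and Lemma \ref{lem.dg}(ii), a subsequence converges locally uniformly to a solution $w$ of $Yw=\dv(\bar A\nabla w)$ in $\R^{2n+1}$, with $\bar A$ constant and elliptic. Interior derivative estimates, applied on $\cQ_R$ with $R\to\infty$, show that $w\in\Pi_2$. Since $w\geq0=w(0)$, we have $w=\frac12Mv\cdot v$ with $M\geq0$. The equation gives $\tr(\bar AM)=0$, so that $w=0$. This contradicts $\sup_{\cQ_1}w\geq\frac12$.
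\end{proof}

\begin{lemma}[Interior smoothness]\label{lem.int}
If $0<u\leq Ld^2$ in $\cQ_d(z_1)$, where $d\leq1$, then for every $j$ we have $\|u_{z_1,d}\|_{C^j(\cQ_{1/2})}\leq c(j,L)$.
\end{lemma}

\begin{proof}
Let $\tilde u:=u_{z_1,d}$, so that $\cP_{z_1,d}\tilde u=0$ in $\cQ_1$. Let $Z^\gamma$ denote a product of $|\gamma|$ of the fields \eqref{eq.Z}. We show by induction on $k$ that $Z^\gamma\tilde u$ and $\nabla Z^\gamma\tilde u$ are locally bounded in $C^\beta_\kin$ for $|\gamma|\leq k$. This suffices, because the fields span $\R^{2n+1}$ at every point. The case $k=0$ follows from \eqref{eq.ulin} and Lemma \ref{lem.kln}(ii).

Assume the claim for $k$, let $|\gamma|=k$, and put $w:=\delta_hZ^\gamma\tilde u$. Then $w$ solves an equation \eqref{eq.lin} in which, locally, $A$ is bounded in $C^\beta_\kin$, $B$ is bounded, and
\[
\|G\|_{C^\beta_\kin}\leq c|h|,\qquad|e|\leq c(|w|+|h|).
\]
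For $k=0$ this follows from the mean value theorem. For $k\geq1$, the function $Z^\gamma\tilde u$ solves a linear equation whose coefficients and data are smooth functions of $z$, $Z^{\gamma'}\tilde u$ and $\nabla Z^{\gamma'}\tilde u$ with $|\gamma'|<k$. By the induction hypothesis their differences are $O(|h|)$ in $C^\beta_\kin$, which gives the same conclusion.

Lemma \ref{lem.kln}(ii) now yields, for $D_1\Subset D_2\Subset\cQ_1$,
\begin{equation}\label{eq.boot}
\|w\|_{C^\beta_\kin(D_1)}+\|\nabla w\|_{C^\beta_\kin(D_1)}\leq c(\|w\|_{L^\infty(D_2)}+|h|).
\end{equation}
So Lemma \ref{lem.iter} applies to $Z^\gamma\tilde u$ with $q=\infty$ and $\theta=\beta/3$, and $|w|\leq c|h|$ locally. Dividing \eqref{eq.boot} by $|h|$ and letting $h\to0$ proves the claim for $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.opt}]
Let $z_1$ lie in a compact subset of $D$, with $u(z_1)>0$. Let $d$ be the largest radius, not exceeding a fixed small constant, for which $u>0$ in $\cQ_d(z_1)$. If $d$ is less than that constant, then $\cQ_d(z_1)\subset\cQ_{cd}(z_2)$ for some zero $z_2$ of $u$. In either case $u\leq cd^2$ in $\cQ_d(z_1)$, by Lemma \ref{lem.growth}. Hence $|\nabla^2u(z_1)|\leq c$ by Lemma \ref{lem.int}. As $\nabla u$ is continuous and vanishes on $\{u=0\}$, it is locally Lipschitz in $v$. The equation then gives $Yu\in L^\infty_\loc$.

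Let $u^h:=u+\delta_hu$ be a translate in an $x$-direction. Let $\mu:=\cP u$, with translate $\mu^h$. Since $\nabla^2u$ is bounded, $\cP u^h=\mu^h+O(|h|)$. Where $u^h>u$ we have $\mu^h=0\leq\mu$, and where $u^h<u$ we have $\mu=0\leq\mu^h$. By \eqref{eq.comp}, the functions $(\delta_hu)_\pm$ are subsolutions with source $c|h|$. Lemma \ref{lem.lip} bounds $\nabla_xu$, and then $\partial_tu=Yu-v\cdot\nabla_xu$ is locally bounded as well.
\end{proof}

\section{Blow-ups}\label{sec4}
Let $z_0\in\Gamma_+$, and let $L$ be the square root of the symmetric part of $\nabla_\xi\bar a(z_0,0)$. We replace $u$ by $g(z_0)^{-1}u(z_0\circ(t,Lx,Lv))$. This preserves the form of $\cP$ and the notion of a regular point, and it depends continuously on $z_0$. Afterwards
\begin{equation}\label{eq.norm}
z_0=0,\qquad g(0)=1,\qquad\text{the symmetric part of }A_0:=\nabla_\xi\bar a(0,0)\text{ is the identity}.
\end{equation}
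We assume \eqref{eq.norm} for the rest of the paper.

\begin{lemma}[Nondegeneracy]\label{lem.nondeg}
There are $c_0>0$ and a neighbourhood $\cU_0$ of the origin such that $\sup_{\cQ_r(z_1)}u\geq c_0r^2$ whenever $z_1\in\overline{\{u>0\}}$ and $\cQ_r(z_1)\subset\cU_0$.
\end{lemma}

\begin{proof}
By continuity, $\bar b(z,u,\nabla u)\leq-\frac12$ in some $\cU_0$. So by \eqref{eq.ulin}, the function $w:=u_{z_1,r}$ satisfies $Yw-\dv(A\nabla w)\leq-\frac12\chi_{\{w>0\}}$. Suppose that $w\leq c_0$ in $\cQ_1$. Lemma \ref{lem.dg}(i) and a test with a cutoff give $|\{w>0\}\cap\cQ_{3/4}|\leq cc_0$. Using that lemma again,
\[
\sup_{\cQ_{1/2}}w\leq c\|w\|_{L^1(\cQ_{3/4})}\leq cc_0^2\leq c_0/4
\]
if $c_0$ is small. Thus $u_{z_1,r/2}\leq c_0$ in $\cQ_1$, and iteration gives $u(z_1)=0$. This proves the claim when $u(z_1)>0$. The general case follows by continuity.
\end{proof}

By Lemma \ref{lem.growth} and Theorem \ref{thm.opt}, the functions $u_{0,r}$ are locally bounded and locally equi-Lipschitz, and $|\nabla_xu_{0,r}|\leq cr$. Their locally uniform limits along sequences $r_k\to0$ are called \emph{blow-ups}. They do not depend on $x$.

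We use the following classification \cite[Section 6]{CPS04}. Let $w\geq0$ solve $\Delta w-\partial_tw=\chi_{\{w>0\}}$ in $\{t<0\}$, with $\nabla^2w$ and $\partial_tw$ bounded and $w(r^2t,rv)=r^2w(t,v)$ for all $r>0$. Then $w=0$, or $w=\frac12(v\cdot e)_+^2$ with $|e|=1$, or
\begin{equation}\label{eq.poly}
w=\tfrac12Mv\cdot v-mt,\qquad M\geq0,\quad m\geq0,\quad\tr M+m=1.
\end{equation}

\begin{proposition}\label{prop.blow}
\textup{(i)} If the origin is regular, every blow-up is of the form $\frac12(v\cdot e)_+^2$ in $\R^{2n+1}$.

\textup{(ii)} If the origin is singular, all blow-ups coincide in $\{t\leq0\}$ with one polynomial $P_0$ of the form \eqref{eq.poly}. If $z_k\in\Sigma$, $z_k\to0$ and $r_k\to0$, then $u_{z_k,r_k}\to P_0$ uniformly in $Q_1$, and the polynomials $P_{z_k}$ at $z_k$ converge to $P_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction to a parabolic equation.} Since $u\geq0$ and $\nabla^2u$ is bounded, $|\nabla u|\leq c\sqrt u\leq c\|z\|$ near the origin. In $\{u>0\}$ the equation holds classically. By \eqref{eq.norm} and Theorem \ref{thm.opt}, it reads $\partial_tu-\Delta u=-1+O(\|z\|)$ there. Let $\bar u(t,v):=\zeta(v)u(t,0,v)$, where $\zeta\geq0$ is a fixed cutoff equal to one near $0$. Both $\partial_t\bar u$ and $\nabla^2\bar u$ are bounded and vanish a.e.\ on $\{\bar u=0\}$. Hence, for small $|t|$,
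\[
\partial_t\bar u-\Delta\bar u=-\chi_{\{\bar u>0\}}+O(|t|^{1/2}+|v|)\quad\text{a.e.}
\]
It follows that every blow-up $w$ solves $\Delta w-\partial_tw=\chi_{\{w>0\}}$ in $\R^{n+1}$. For two solutions $w,w'$ of this equation, $|w-w'|$ is subcaloric. Solutions of quadratic growth are therefore determined by their values for $t\leq0$. In particular, by Lemma \ref{lem.nondeg}, no blow-up vanishes identically in $\{t\leq0\}$.

\emph{Step 2: Homogeneity.} For large $s$, let $V(s,y):=e^s\bar u(-e^{-s},e^{-s/2}y)$. Then $|\nabla^2V|\leq c$, $V+|V_s|\leq c(1+|y|^2)$ and
\[
V_s=\mathcal LV-\chi_{\{V>0\}}+E,\qquad\mathcal L:=\Delta-\tfrac12y\cdot\nabla+1,\qquad|E|\leq ce^{-s/2}(1+|y|).
\]
Let $d\omega:=(4\pi)^{-n/2}e^{-|y|^2/4}dy$, let $\|\cdot\|_\omega$ be the norm of $L^2(\omega)$, and set
\[
W(V):=\int\big(\tfrac12|\nabla V|^2-\tfrac12V^2+V\big)\,d\omega.
\]
Since $V_s=0$ a.e.\ on $\{V=0\}$,
\[
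\frac d{ds}W(V)=-\int(V_s-E)V_s\,d\omega\leq-\tfrac12\|V_s\|_\omega^2+ce^{-s}.
\]
As $W(V)$ is bounded, it has a limit $W_\infty$, we have $W(V(s))\geq W_\infty-ce^{-s}$, and $\|V_s\|_\omega^2$ is integrable at infinity. Hence every blow-up $w$ is homogeneous in $\{t<0\}$, and $W(w(-1,\cdot))=W_\infty$.

For a homogeneous solution, $W(w(-1,\cdot))=\frac12\int w(-1,\cdot)\,d\omega$. This equals $\frac14$ for half-space solutions and $\frac12$ for the polynomials \eqref{eq.poly}. So all blow-ups are of the same type. In the first case, Lemma \ref{lem.nondeg} shows that $u_{0,r_k}$ eventually vanishes on any compact subset of $\{v\cdot e<0\}$, and the origin is regular. In the second case the origin is singular, because the zero set of \eqref{eq.poly} is a null set. Together with Step 1 this proves (i).

\emph{Step 3: Uniqueness at singular points.} Let $W_\infty=\frac12$, and let $\bar P\geq0$ be the value at $t=-1$ of any polynomial \eqref{eq.poly}. Since $\mathcal L\bar P=1$, the function $w:=V-\bar P$ satisfies
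\[
w_s=\mathcal Lw+\chi_{\{V=0\}}+E,\qquad\int(|\nabla w|^2-w^2)\,d\omega=2\big(W(V)-\tfrac12\big)\geq-ce^{-s}.
\]
On $\{V=0\}$ we have $w\leq0$. Therefore $\frac d{ds}\|w\|_\omega^2\leq ce^{-s/2}$, and
\begin{equation}\label{eq.mon}
\|V(s)-\bar P\|_\omega^2\leq\|V(s_0)-\bar P\|_\omega^2+ce^{-s_0/2}\quad\text{for }s\geq s_0.
\end{equation}
Choosing $\bar P=\bar P_0$ from one blow-up shows that $V(s)\to\bar P_0$. So the blow-up is unique in $\{t\leq0\}$.

Let $V_k$ be the function $V$ obtained after normalizing at $z_k\in\Sigma$. The constant in \eqref{eq.mon} is uniform in $k$, and $V_k(s_0)\to V(s_0)$ for fixed $s_0$. Thus
\[
\limsup_{k\to\infty}\sup_{s\geq s_0}\|V_k(s)-\bar P_0\|_\omega^2\leq\|V(s_0)-\bar P_0\|_\omega^2+ce^{-s_0/2},
\]
and the right-hand side tends to zero as $s_0\to\infty$. This gives $P_{z_k}\to P_0$. It also shows that every locally uniform limit of $u_{z_k,r_k}$, which is again independent of $x$, equals $P_0$ in $\{t\leq0\}$.
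\end{proof}

\section{Improvement of flatness and proofs of the main results}\label{sec5}
Let the origin be a regular point satisfying \eqref{eq.norm}. After a simultaneous rotation of $x$ and $v$, we may assume that $\frac12(v_n)_+^2$ is a blow-up. Fix an integer $N\geq4$. Constants may now depend on $N$.

\subsection{Approximate solutions}
For $\phi\in\Pi_{N-1}$ we put
\[
U[\phi]:=\tfrac12(\phi_+)^2,\qquad R_{z_1,r}[\phi]:=\cP_{z_1,r}(\tfrac12\phi^2).
\]
Let $T_{z_1,r}[\phi]\in\Pi_{N-2}$ be the Taylor polynomial of $R_{z_1,r}[\phi]$ at the origin, of kinetic degree $N-2$. We call $\phi$ \emph{admissible at $(z_1,r)$} if $T_{z_1,r}[\phi]=0$. For $\phi^{(s)}:=s^{-1}\phi\circ S_s$ we have
\begin{equation}\label{eq.Rscale}
R_{z_1,rs}[\phi^{(s)}]=R_{z_1,r}[\phi]\circ S_s.
\end{equation}
So $\phi$ is admissible at $(z_1,r)$ if and only if $\phi^{(s)}$ is admissible at $(z_1,rs)$.

By \eqref{eq.scale}, $R_{z_1,r}[\phi](z)$ is smooth in $(z_1,r,\phi,z)$ up to $r=0$. By \eqref{eq.norm},
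\begin{equation}\label{eq.R0}
R_{0,0}[v_n+p]=\cK(v_np)+\tfrac12\cK(p^2).
\end{equation}

\begin{lemma}[Correction of polynomials]\label{lem.corr}
If $|z_1|+r+|\phi-v_n|_*$ is small enough, there is $\tilde\phi\in\Pi_{N-1}$, admissible at $(z_1,r)$, with $|\tilde\phi-\phi|_*\leq c|T_{z_1,r}[\phi]|_*$.
\end{lemma}

\begin{proof}
By \eqref{eq.R0}, $T_{0,0}[v_n]=0$, and the derivative of $T_{0,0}$ at $v_n$ is $p\mapsto\cK(v_np)$. By the inverse function theorem with parameters, it suffices to show that $q\mapsto\cK(v_n^2q)$ is a bijection of $\Pi_{N-2}$. Let $q\neq0$, and write $q=v_n^jq_j+O(v_n^{j+1})$ with $q_j\neq0$ independent of $v_n$. Then
\[
\cK(v_n^2q)=-(j+2)(j+1)v_n^jq_j+O(v_n^{j+1})\neq0.
\]
So the map is injective, and hence bijective.
\end{proof}

\begin{lemma}[Comparison across the free boundaries]\label{lem.sub}
Let $|z_1|+r$ be small, and let $|\phi-v_n|_*\leq1$. Then $(u_{z_1,r}-U[\phi])_\pm$ are subsolutions in $\cQ_1$ with source $\|R_{z_1,r}[\phi]\|_{L^\infty(\cQ_1)}$.
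\end{lemma}

\begin{proof}
We omit the indices $z_1,r$. The function $U[\phi]$ is $C^{1,1}$. We have $\cP U[\phi]=R[\phi]$ in $\{\phi>0\}$, and $\cP U[\phi]=\cP0>0$ a.e.\ in $\{\phi\leq0\}$. Where $u>U[\phi]$, we have $u>0$, so that $\cP u-\cP U[\phi]=-\cP U[\phi]\leq|R[\phi]|$. Where $u<U[\phi]$, we have $\phi>0$, so that $\cP u-\cP U[\phi]\geq-|R[\phi]|$. Now apply \eqref{eq.comp}.
\end{proof}

\subsection{Improvement of flatness of arbitrary order}

\begin{lemma}\label{lem.flat}
There are $\rho\in(0,\frac14)$, $c_1>0$ and $\sigma>0$ with the following property. Let $|z_1|+r\leq\sigma$ and $0<\varepsilon\leq\sigma$. Let $\phi$ be admissible at $(z_1,r)$, with
\begin{equation}\label{eq.hyp}
|\phi-v_n|_*\leq\sigma,\qquad\|R_{z_1,r}[\phi]\|_{L^\infty(\cQ_1)}\leq\sigma\varepsilon,\qquad\|u_{z_1,r}-U[\phi]\|_{L^\infty(\cQ_1)}\leq\varepsilon.
\end{equation}
Then there is $\phi'$, admissible at $(z_1,r)$, such that
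\[
|\phi'-\phi|_*\leq c_1\varepsilon,\qquad\|u_{z_1,r}-U[\phi']\|_{L^\infty(\cQ_\rho)}\leq\rho^{N+\frac12}\varepsilon.
\]
\end{lemma}

\begin{proof}
Let $c_1:=c_*+1$, with $c_*$ from Lemma \ref{lem.half}. The value of $\rho$ is fixed at the end and does not depend on the sequences below. Suppose that the claim fails for $z_k,r_k,\varepsilon_k,\phi_k$ and $\sigma_k\to0$. We use the index $k$ in place of $(z_k,r_k)$, and set
\[
H_k:=\frac{u_k-U[\phi_k]}{\varepsilon_k}.
\]

\emph{Step 1: The limit.} We have $|H_k|\leq1$. By Lemmas \ref{lem.sub} and \ref{lem.dg}(i), $\nabla H_k$ is bounded in $L^2_\loc(\cQ_1)$. Moreover, $\phi_k\to v_n$ and $u_k\to\frac12(v_n)_+^2$ uniformly in $\cQ_1$.

On a compact subset of $\cQ_1\cap\{v_n<0\}$, we have $\phi_k<0$ for large $k$, and also $u_k=0$ by Lemma \ref{lem.nondeg}. So $H_k=0$ there.

On a compact subset of $\cQ_1\cap\{v_n>0\}$, both $u_k$ and $\phi_k$ are positive for large $k$. By \eqref{eq.diff},
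\[
YH_k-\dv(A_k\nabla H_k)=B_k\cdot\nabla H_k+C_kH_k-\varepsilon_k^{-1}R_k[\phi_k]
\]
there. By \eqref{eq.scale}, $|B_k|+|C_k|\leq cr_k$. Also $A_k\to A_0$ uniformly, because $r_k\nabla u_k=(\nabla u)(z_k\circ S_{r_k}\cdot)\to0$ by Lemma \ref{lem.basic}. Lemma \ref{lem.dg}(ii) gives a subsequence which converges locally uniformly in $\cQ_1\cap\{v_n>0\}$.

By dominated convergence, $H_k\to H$ in $L^1(\cQ_1)$, and $H$ satisfies the hypotheses of Lemma \ref{lem.half}. Let $p$ be the polynomial given by that lemma.

\emph{Step 2: The new polynomial.} The derivative of $R_k$ at $\phi_k$ in the direction $p$ converges to $\cK(v_np)=0$, together with all its $z$-derivatives. Since $T_k[\phi_k]=0$, we get $T_k[\phi_k+\varepsilon_kp]=o(\varepsilon_k)$. Lemma \ref{lem.corr} provides admissible polynomials
\[
\phi_k'=\phi_k+\varepsilon_kp+o(\varepsilon_k).
\]
They satisfy $|\phi_k'-\phi_k|_*\leq c_1\varepsilon_k$ for large $k$. Uniformly in $\cQ_1$,
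\[
R_k[\phi_k']=R_k[\phi_k]+o(\varepsilon_k)=o(\varepsilon_k),\qquad\frac{U[\phi_k']-U[\phi_k]}{\varepsilon_k}\to(v_n)_+p.
\]

\emph{Step 3: Conclusion.} Let $H_k':=(u_k-U[\phi_k'])/\varepsilon_k$. Then $H_k'\to H-(v_n)_+p$ in $L^1(\cQ_1)$. By Lemma \ref{lem.sub}, the functions $(H_k')_\pm$ are subsolutions with sources tending to zero. Lemma \ref{lem.dg}(i), rescaled to $\cQ_{2\rho}$, and Lemma \ref{lem.half} give
\[
\limsup_{k\to\infty}\|H_k'\|_{L^\infty(\cQ_\rho)}\leq\frac c{|\cQ_{2\rho}|}\int_{\cQ_{2\rho}}|H-(v_n)_+p|\,dz\leq c\rho^{N+1}.
\]
Here $c$ depends only on $n$, $N$ and $\Lambda$. If $c\rho^{1/2}<1$, then $\phi_k'$ has the required properties for large $k$, a contradiction.
\end{proof}

\begin{proposition}[Expansions of order $N$]\label{prop.exp}
There are $K,r_1>0$ and a neighbourhood $\cU$ of the origin with the following property. For every $z_1\in\Gamma\cap\cU$ there is $\phi_{z_1}\in\Pi_{N-1}$ with $|\phi_{z_1}|_*\leq K$ such that, for $\|z\|\leq r_1$,
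\begin{equation}\label{eq.exp}
|\phi_{z_1}(z)-v_n|\leq\tfrac14\|z\|,\qquad|u(z_1\circ z)-U[\phi_{z_1}](z)|\leq K\|z\|^{N+\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
We first choose $\varepsilon$ small. Then we choose $r_0$ small, from the sequence defining the blow-up, and finally we choose $\cU$ small. By the continuity of $u$ and Lemma \ref{lem.corr}, for every $z_1\in\Gamma\cap\cU$ there is $\phi_0$, admissible at $(z_1,r_0)$, with
\[
|\phi_0-v_n|_*\leq\varepsilon,\qquad\|u_{z_1,r_0}-U[\phi_0]\|_{L^\infty(\cQ_1)}\leq\varepsilon.
\]
Put $s_j:=\rho^j$ and $\varepsilon_j:=\varepsilon s_j^{N-3/2}$. We construct polynomials $\phi_j$, admissible at $(z_1,r_0)$, such that
\begin{equation}\label{eq.ind}
\|u_{z_1,r_0s_j}-U[\phi_j^{(s_j)}]\|_{L^\infty(\cQ_1)}\leq\varepsilon_j,\qquad|(\phi_{j+1}-\phi_j)^{(s_j)}|_*\leq c_1\varepsilon_j.
\end{equation}
Suppose that $\phi_0,\dots,\phi_j$ have been found. By \eqref{eq.ind}, for $i<j$ and $k\leq N-1$,
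\begin{equation}\label{eq.coef}
\text{the coefficients of degree $k$ of }\phi_{i+1}-\phi_i\text{ are bounded by }c_1\varepsilon s_i^{N-\frac12-k}.
\end{equation}
Hence $|\phi_j-v_n|_*\leq c_2\varepsilon$, with $c_2$ independent of $j$ and $\varepsilon$. We verify the first two conditions in \eqref{eq.hyp} for $\eta:=\phi_j^{(s_j)}$ at $(z_1,r_0s_j)$, with $\varepsilon_j$ in place of $\varepsilon$.

The coefficients of $\eta-v_n$ of positive degree are at most $c_2\varepsilon$. So $|\eta-\eta(0)|\leq2\|z\|$ in $\cQ_1$. If $\eta(0)\geq0$, then $\frac12\eta(0)^2\leq\varepsilon_j$, because $u(z_1)=0$. If $\eta(0)<0$, then $U[\eta]=0$ in $\cQ_s$ for $s:=\min\{1,|\eta(0)|/2\}$, and Lemma \ref{lem.nondeg} gives $c_0s^2\leq\varepsilon_j$. In both cases
\begin{equation}\label{eq.const}
|\phi_j(0)|=s_j|\eta(0)|\leq cs_j\varepsilon_j^{1/2},
\end{equation}
and $|\eta-v_n|_*\leq\sigma$ if $\varepsilon$ is small.

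Next, let $p:=\phi_j-v_n$. By \eqref{eq.R0},
\[
R_{z_1,r_0}[\phi_j]=\cK(v_np)+F,\qquad\|F\|_{C^{N-1}(\cQ_1)}\leq c(\varepsilon^2+|z_1|+r_0).
\]
We have $\cK(v_np)\in\Pi_{N-2}$, and $\phi_j$ is admissible. Therefore $R_{z_1,r_0}[\phi_j]$ is exactly the remainder of $F$ after subtracting its Taylor polynomial of kinetic degree $N-2$. With \eqref{eq.Rscale} we obtain
\[
\|R_{z_1,r_0s_j}[\eta]\|_{L^\infty(\cQ_1)}\leq c(\varepsilon^2+|z_1|+r_0)s_j^{N-1}\leq\sigma\varepsilon_j,
\]
by the choice of $\varepsilon$, $r_0$ and $\cU$. So Lemma \ref{lem.flat} applies to $\eta$. After scaling back, it provides $\phi_{j+1}$.

By \eqref{eq.coef} and \eqref{eq.const}, the polynomials $\phi_j$ converge to some $\phi$ with $\phi(0)=0$ and $|\phi-v_n|_*\leq c_2\varepsilon$. Moreover, $|\phi-\phi_j|\leq cs_j^{N-1/2}$ and $|\phi|+|\phi_j|\leq cs_j$ in $\cQ_{s_j}$. Together with \eqref{eq.ind}, this gives $|u_{z_1,r_0}-U[\phi]|\leq c\|z\|^{N+1/2}$ in $\cQ_1$. We take $\phi_{z_1}:=\phi^{(1/r_0)}$ and $r_1:=r_0/2$.
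\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm.reg}]
Let $m\geq1$, and apply Proposition \ref{prop.exp} with $N=3m+1$. For $z_1\in\Gamma\cap\cU$, put $\Phi_{z_1}(z):=\phi_{z_1}(z_1^{-1}\circ z)$. These are polynomials in $z$ of bounded degree and with bounded coefficients. We shrink $\cU$ when necessary.

\emph{Step 1: $\Gamma$ lies in a $C^m$ graph.} Let $z_1,z_2\in\Gamma\cap\cU$ and $d:=|z_1-z_2|^{1/3}$. Consider the points $z=z_2\circ S_d\zeta$ with $\zeta$ in the fixed open set $\cQ_1\cap\{v_n>\frac12\}$. They lie in $\cQ_{cd}(z_1)$. By \eqref{eq.exp},
\[
\Phi_{z_2}(z)\geq d/4,\qquad|(\Phi_{z_1}(z))_+^2-\Phi_{z_2}(z)^2|\leq cd^{N+\frac12}.
\]
For small $d$ it follows that $\Phi_{z_1}(z)>0$ and $|\Phi_{z_1}(z)-\Phi_{z_2}(z)|\leq cd^{N-1/2}$. This difference is a polynomial in $\zeta$ of bounded degree, so all its coefficients obey the same bound. A derivative in $z$ costs at most a factor $cd^{-3}$. Thus
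\[
|D^j(\Phi_{z_1}-\Phi_{z_2})(z_2)|\leq cd^{N-\frac12-3j}=c|z_1-z_2|^{m-j+\frac16}\qquad\text{for }0\leq j\leq m.
\]
Hence the $m$-jets of $\Phi_{z_1}$ at $z_1$ satisfy the hypotheses of Whitney's extension theorem \cite{Whi34}. We obtain a $C^m$ function which has these jets on $\Gamma$ near the origin. It vanishes on $\Gamma$, and its $v_n$-derivative at the origin is positive. So near the origin, $\Gamma$ is contained in a $C^m$ graph $\{v_n=\gamma(t,x,v')\}$, where $v=(v',v_n)$.

\emph{Step 2: $\Gamma$ is the whole graph, and it is smooth.} Let $\lambda>0$ be small and $z_\pm:=(0,0,\pm\lambda e_n)$. By \eqref{eq.exp} at the origin, $u(z_+)>0$, and $u\leq c\lambda^{N+1/2}$ in $\cQ_{\lambda/4}(z_-)$. By Lemma \ref{lem.nondeg}, $u$ vanishes near $z_-$. So for $(t,x,v')$ near zero, the segment $|v_n|\leq\lambda$ meets $\Gamma$. By Step 1 it does so only at $v_n=\gamma(t,x,v')$. Consequently, near the origin,
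\[
\{u>0\}=\{v_n>\gamma(t,x,v')\}.
\]
For $m=1$, this shows that the contact set has density $\frac12$ at all points of $\Gamma$ near the origin. These points are therefore regular. Applying the result at each of them, for every $m$, gives $\gamma\in C^\infty$.

\emph{Step 3: Smoothness of $u$ up to $\Gamma$.} Fix $j\geq1$, and use Proposition \ref{prop.exp} with $N=6j$. A point of $\{u>0\}$ near the origin can be written as $z=z_1\circ(0,0,de_n)$, with $z_1\in\Gamma$ and $d>0$ small. By \eqref{eq.exp}, in $\cQ_{d/4}(z)$ we have $\Phi_{z_1}\geq d/4$ and $0<u\leq cd^2$. So $w:=(u-\frac12\Phi_{z_1}^2)_{z,d/4}$ satisfies
\[
\|w\|_{L^\infty(\cQ_1)}\leq cd^{N-\frac32},\qquad\|w\|_{C^{2j}(\cQ_{1/2})}\leq c,
\]
by \eqref{eq.exp} and Lemma \ref{lem.int}. Interpolation gives $\|w\|_{C^j(\cQ_{1/4})}\leq cd^{3j-3/4}$. Scaling back, we find $|D^j(u-\frac12\Phi_{z_1}^2)(z)|\leq c$. Thus every derivative of $u$ in $\{u>0\}$ is bounded near every regular point, and $u$ is smooth up to the graph.

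On the graph $u=\partial_{v_n}u=0$, and $\partial_{v_n}^2u(0)>0$ by \eqref{eq.exp}. Hence $u=\frac12(v_n-\gamma)_+^2q$ with $q$ smooth and positive near the origin. We take $\Phi:=(v_n-\gamma)\sqrt q$ and undo the normalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sing}]
By Theorem \ref{thm.reg}, $\Sigma$ is relatively closed in $\Gamma_+$. After undoing the normalization, Proposition \ref{prop.blow}(ii) gives \eqref{eq.sing}, the conditions on $M_{z_0}$ and $m_{z_0}$, and the continuity of $z_0\mapsto P_{z_0}$. Its statement on sequences gives the uniformity on compact sets.

For the last claim we argue as in \cite{Caf98}. Let $F$ be the intersection of $\{v:(t_0,x_0,v)\in\Sigma\}$ with a small closed ball around $v_0$. For $v_1\in F$, put $p_{v_1}(v):=\frac12M_{(t_0,x_0,v_1)}(v-v_1)\cdot(v-v_1)$. By \eqref{eq.sing}, uniformly for $v_1,v_2\in F$, we have $|p_{v_1}-p_{v_2}|=o(|v_1-v_2|^2)$ on the ball of radius $|v_1-v_2|$ around $v_2$. Whitney's theorem gives a $C^2$ function $h$ with $\nabla h=0$ on $F$ and $\nabla^2h(v_0)=M_{z_0}$. By the implicit function theorem, near $v_0$ the set $\{\nabla h=0\}$ lies in a $C^1$ manifold of dimension $\dim\ker M_{z_0}$.
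\end{proof}

\end{document}
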